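\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{dummy}{}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}
\newtheorem{result}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fM}{\mathfrak{M}}
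\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Nonlinear Sigma Models with Superpotential]{Nonlinear Sigma Models with Superpotential in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a cohomological field theory, in all genera and on all sectors, for every semiprojective orbifold carrying a quasihomogeneous function with proper critical locus. No presentation as a GIT quotient is used, and the R-symmetry may act nontrivially on the critical locus. In particular, the negative phase of every quasismooth weighted complete intersection carries a cohomological field theory with flat unit. When the R-symmetry fixes the critical locus, a second version of the construction extends the known narrow invariants to the whole state space. In a geometric phase, this version recovers the full Gromov--Witten theory of the critical locus, primitive classes included, with no convexity assumption.
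\end{abstract}

\maketitle

\section{Introduction}

According to Witten \cite{Witten}, each phase of a gauged linear sigma model (GLSM) is described at low energy by a nonlinear sigma model with superpotential. The data of such a model are an orbifold $X$, a function $W:X\to\C$ with proper critical locus, and a $\C^*$-action, the \emph{R-symmetry}, under which $W$ has weight one. The gauge group does not appear in this list, and physicists expect a topological field theory for every such pair $(X,W)$ \cite{GS}. In mathematical terms, there should be a cohomological field theory (CohFT) on the orbifold cohomology of $X$ relative to a Milnor fiber of $W$. It should reduce to Gromov--Witten theory when $W=0$ and to the singularity theory of Fan--Jarvis--Ruan \cite{FJR} when $X=[\C^N/G]$.

The difficulties are already visible for a complete intersection in weighted projective space, whose two phases were compared in genus zero by Clader--Ross \cite{CR}. Their comparison involves only the narrow sectors of the negative phase and the ambient cohomology of the positive phase, and it requires two numerical hypotheses on the weights and degrees. Moreover, when the degrees of the equations differ, the R-symmetry moves the critical locus of the negative phase. The usual analogue of stable maps is then unavailable. One must use quasimaps, which depend on the presentation of $X$ and need not satisfy the string equation.

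In this paper, we construct the nonlinear theory directly.

\begin{result}[see Theorem \ref{main1} and Corollary \ref{unit} for precise statements]
Every semiprojective pair $(X,W)$ with R-symmetry and proper critical locus defines a CohFT with flat unit on its full state space.
\end{result}

The model is called \emph{good} if the R-symmetry fixes the critical locus pointwise (cf.\ \cite{BMP}). This is the situation in which stable maps with fields have been studied, and here we can extend the existing narrow invariants themselves.

\begin{result}[see Theorems \ref{main2} and \ref{main3} for precise statements]
For a good model, the cosection-localized narrow invariants of stable R-maps extend to a CohFT on the full state space. For the model defined by a regular section of a vector bundle, this CohFT is, up to an explicit sign, the entire Gromov--Witten theory of the zero locus.
\end{result}

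Let us compare these statements with earlier work. For $X=[\C^N/G]$, CohFTs with broad sectors were constructed by Fan--Jarvis--Ruan \cite{FJR}, Polishchuk--Vaintrob \cite{PV}, and Kiem--Li \cite{KL2}. The cosection technique of \cite{KL} gives narrow or compact-type invariants for many more models \cite{CL,CLL,Clader,FJRnew}, including the hybrid targets of Chen--Janda--Ruan \cite{CJR}, from whom we take the language of R-maps. Broad sectors were included for convex hybrid models by Ciocan-Fontanine--Favero--Gu\'er\'e--Kim--Shoemaker \cite{CFGKS}, and for GIT quotients of vector spaces by Favero--Kim \cite{FK}; the latter is the closest result to Theorem 1. In each of these works, the target is a linear GIT quotient or is built from vector bundles. Our target can be, for example, an equivariant resolution of any isolated graded singularity. The last assertion of Theorem 2 extends the theorem of Chang--Li \cite{CL} and its generalizations \cite{KO,CJW} to the full state space.

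The proof has three ingredients. First, we twist maps by the log-canonical bundle of a fixed base curve, pulled back to the curve on which bubbling occurs. Our maps are then stable sections of an $X$-bundle, as in Seidel's construction \cite{Seidel}, and properness holds for any R-symmetry. Second, we represent states by cycles in the real half-space $\{\re W\geq0\}$ and specialize these cycles to the normal cone along a real ray. The resulting virtual pullback is a simple topological relative of the constructions of Kiem--Li \cite{KL,KL2} and Kinjo \cite{Kinjo}. Closely related ideas appear in work of Khan, Kinjo, Park, and Safronov on microlocal pullbacks, Lagrangian classes, and the GLSM. Third, we allow the base curve to be unstable. The gluing axiom then produces a vacuum vector in the sense of Teleman \cite{Teleman}, and hence a flat unit.

We do not prove a phase transition theorem here; for the quintic in all genera, see Guo--Janda--Ruan \cite{GJR}. Nor do we compare the theory of Theorem 1, in general, with that of Theorem 2 or with the quasimap theory of \cite{CR}. We expect them to differ by mirror maps.

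\subsection{Precise statements of results}\label{precise}

We write $|X|$ for the coarse space of a Deligne--Mumford stack $X$.

\begin{definition}
A \emph{Landau--Ginzburg space} is a smooth separated Deligne--Mumford stack $X$ with a $\C^*$-action and a function $W$ of weight one, such that:
\begin{enumerate}
\item the ring $A=\Gamma(X,\O_X)$ is finitely generated and nonnegatively graded with $A_0=\C$, and $|X|\to\Spec A$ is projective;
\item the critical locus $\Crit(W)$ is proper.
\end{enumerate}
It is \emph{good} if $\C^*$ fixes every point of $|\Crit(W)|$.
\end{definition}

Put $\fX=[X/\C^*]$, and let $T$ be the relative tangent bundle of $\zeta:\fX\to B\C^*$. Fix an equivariant ample line bundle $\cL$ on $|X|$. The Novikov ring $\Lambda$ consists of the sums $\sum a_\beta Q^\beta$, with $a_\beta\in\Q$ and $\beta\in H_2(\fX,\Q)$, that have finitely many terms below any given value of $\cL\cdot\beta$.

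Let $I$ be the rigidified inertia stack of $X$ \cite{AGV}. The \emph{state space} is
\[
\cH:=H^*\big(I,\{\re W<0\};\Q\big).
\]
The degree of a class is its cohomological degree plus twice the age of its sector. All signs follow the Koszul rule for the cohomological degree. In Section \ref{setup}, we define a perfect pairing $\eta$ on $\cH$. We denote its inverse by $\sum_\mu\Phi_\mu\otimes\Phi^\mu$.

\begin{theorem}\label{main1}
Every Landau--Ginzburg space determines $S_n$-equivariant maps
\[
\Omega_{g,n}=\sum_\beta Q^\beta\,\Omega_{g,n,\beta}:\cH^{\otimes n}\to H^*(\M_{g,n})\otimes\Lambda
\qquad(2g-2+n>0)
\]
and a vector $v(z)\in\cH\otimes\Lambda[[z]]$ with the following properties.
\begin{enumerate}[(i)]
\item \emph{Gluing:} The pullbacks of $\Omega_{g,n}$ under the nonseparating and separating gluing maps are
\[
\sum_\mu\Omega_{g-1,n+2}(-,\Phi_\mu,\Phi^\mu)\quad\text{and}\quad
\sum_\mu\Omega_{g_1,n_1+1}(-,\Phi_\mu)\,\Omega_{g_2,n_2+1}(\Phi^\mu,-).
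\]
\item \emph{Vacuum:} If $\pi$ forgets the last marking, then
\[
\Omega_{g,n+1}\big(\phi_1,\dots,\phi_n,v(\psi_{n+1})\big)=\pi^*\Omega_{g,n}(\phi_1,\dots,\phi_n).
\]
Moreover, $\Omega_{0,3}(\phi_1,\phi_2,v(0))=\eta(\phi_1,\phi_2)$.
\item \emph{Dimension:} The class $\Omega_{g,n,\beta}(\phi_1,\dots,\phi_n)$ has degree
\[
\sum_i\deg\phi_i+2(g-1)\dim X-2c_1(T)\cdot\beta.
\]
\end{enumerate}
\end{theorem}

The classes $\Omega_{g,n,\beta}$ are virtual counts of sections of $X$-bundles; they are given in Definition \ref{classes}.

\begin{corollary}\label{unit}
The translation of $\Omega$ by $z\big(v(z)-v(0)\big)$ is a CohFT with flat unit $\one=v(0)$. In particular, $\cH\otimes\Lambda$ is a unital Frobenius algebra.
\end{corollary}

For good spaces there is a second moduli problem. A \emph{stable R-map} is a representable map $f:C\to\fX$ from a twisted curve, with an isomorphism $\zeta\circ f\cong\omega_{C,\log}$, having finitely many automorphisms. A sector is \emph{narrow} if the corresponding component of $I$ is proper.

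\begin{theorem}\label{main2}
If $(X,W)$ is good, then the stacks of stable R-maps define classes $\Omega^R_{g,n}$ and a vector $v^R(z)$ satisfying the conclusions of Theorem \ref{main1} and Corollary \ref{unit}. On narrow insertions, $\Omega^R$ is given by the cosection-localized virtual cycle of Kiem--Li.
\end{theorem}

The moduli problems defining $\Omega$ and $\Omega^R$ coincide if the action is trivial or if $X=[\C^N/G]$. In the first case, both give Gromov--Witten theory. In the second, both give the virtual cycle of \cite{CLL} on narrow sectors.

Finally, let $E$ be a vector bundle on a smooth Deligne--Mumford stack $Y$ with projective coarse space, and let $s$ be a section vanishing transversally along $Z$. Let $X$ be the total space of $E^\vee$, with $\C^*$ scaling the fibers, and put $W=\langle p,s\rangle$ for $p\in E^\vee$. Assume that $X$ satisfies condition (1), as it does when $E$ is a sum of ample line bundles. Then $(X,W)$ is good, with critical locus $Z$. The class of an R-map is determined by $g$, $n$, and its image in $H_2(Y,\Q)$.

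\begin{theorem}\label{main3}
In this situation, there is a natural isomorphism $\cH\cong H^*_{CR}(Z)$ under which $\Omega^R_{g,n,\beta}(\phi_1,\dots,\phi_n)$ is the pushforward to $\M_{g,n}$ of
\[
(-1)^{\chi}\prod_{i=1}^n\ev_i^*(\phi_i)\cap[\M_{g,n}(Z,\beta)]^{\vir}.
\]
Here $\beta$ is regarded as a class on $Y$, and $\chi=\chi(C,f^*E(-\Sigma))$, where $\Sigma\subset C$ is the divisor of markings.
\end{theorem}

\subsection{Plan of the paper}

Section \ref{setup} introduces the state space and the moduli spaces, and proves that the degeneracy locus of the cosection is proper. Section \ref{virtual} constructs the virtual pullback and defines the classes for an arbitrary family of prestable curves. We prove the gluing formula in Section \ref{gluing}. In Section \ref{vacuum}, we apply it to unstable curves and deduce Theorems \ref{main1} and \ref{main2}. Theorem \ref{main3} is proved in Section \ref{ci}, where we also return to weighted complete intersections.

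\section{Definitions and Setup}\label{setup}

\subsection{Input data}

Fix a Landau--Ginzburg space. Its \emph{core} $X_c$ is the fiber of $X\to\Spec A$ over the vertex. The core is proper. It contains $\Crit(W)$, because the image of $\Crit(W)$ in $\Spec A$ is finite and invariant.

Fractional R-charges are accounted for by the stack structure. For example, let $\Spec A'$ be a normal positively graded variety that is smooth away from its vertex, and let $W\in A'_d$ have no critical point away from the vertex. If $X'$ is an equivariant projective resolution of the vertex, then $X=[X'/\mu_d]$ is a Landau--Ginzburg space. Here $\fX=[X'/\C^*]$, and $\zeta$ is induced by the $d$th power.

\subsection{Homology}

All coefficients are rational. For a stack with a given function $w$, a superscript $+$ denotes the closed subset $\{\re w\geq0\}$. On a product, the given function is the sum of the functions on the factors.

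Let $F$ be a locally closed semialgebraic subset of an algebraic stack, with a map $p:F\to S$. We use the relative Borel--Moore homology
\[
\bH(F/S):=H^*(F,p^!\Q_S),
\]
and we omit $S$ when it is a point. The sheaf operations are those of \cite{KS}, extended to stacks by smooth descent; compare \cite{Khan}. These groups have base change along any $S'\to S$, products over $S$, pushforward along proper Deligne--Mumford morphisms, and pullback along flat local complete intersection morphisms. They also have localization sequences, and pullback to a vector bundle stack is an isomorphism.

We will repeatedly use the vanishing of the Borel--Moore homology of $[0,1)$. It implies the following:
\begin{equation}\label{halfline}
\begin{gathered}
\text{if $F\to F'$ is a map over $S$ that is locally a product}\\
\text{with a closed half-space, then $\bH(F/S)=0$.}
\end{gathered}
\end{equation}

\subsection{State space}

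The stack $I$ parameterizes representable maps to $X$ from gerbes banded by $\mu_r$. It is smooth, and $r$ is a locally constant function on it. It inherits the action and the function $W$. It also inherits a proper core containing the critical points of $W$, since $dW$ is invariant under isotropy groups. By Poincar\'e duality,
\[
\cH=\bH(I^+).
\]
Let $\tau:I\to I$ be the involution that inverts the band and acts by $-1\in\C^*$. Then $W\circ\tau=-W$.

Choose homogeneous generators $a_j\in A$ of positive weights $k_j$, and a common multiple $m$ of these weights. The function
\[
N=\Big(\sum_j|a_j|^{2m/k_j}\Big)^{1/2m}
\]
on $I$ is proper and homogeneous of weight one under $\R_{>0}$. It vanishes exactly on the core and is smooth elsewhere. Put $I_\epsilon=\{\re W\geq\epsilon N\}$.

\begin{lemma}\label{thimbles}
\begin{enumerate}[(i)]
\item The product map $\cH\otimes\cH\to\bH\big((I\times I)^+\big)$ is an isomorphism.
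\item For small $\epsilon>0$, the map $\bH(I_\epsilon)\to\cH$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $I^+\times I^+$ in $(I\times I)^+$ is the disjoint union of
\[
\{(x,y)\mid \re W(x)<0,\ \re W(y)\geq-\re W(x)\}
\]
and its mirror image. Scaling $y$ identifies this set with the product of $[1,\infty)$ and the locus where the second inequality is an equality. Thus (i) follows from \eqref{halfline} and the K\"unneth formula.

The function $\re W/N$ descends to the quotient of the complement of the core by $\R_{>0}$, which is a compact orbifold. Zero is a regular value, because $W$ has no critical points outside the core. So, for small $\epsilon$, the set $I^+\setminus I_\epsilon$ is a product with $[0,\epsilon)$. This proves (ii).
\end{proof}

The intersection $I_\epsilon\cap\tau(I^+)$ is the core, which is compact. We may therefore define
\[
\eta(\phi_1,\phi_2):=\int_I r^{-1}\,\phi_1\cdot\tau_*\phi_2,
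\]
where $\phi_1$ is represented on $I_\epsilon$. The function $W(x)+W(y)$ vanishes on the image of the finite map $\delta=(\mathrm{id},\tau):I\to I\times I$. By Lemma \ref{thimbles}(i), we obtain a class
\[
\Delta:=\delta_*\big(r\,[I]\big)\in\bH\big((I\times I)^+\big)=\cH\otimes\cH.
\]

\begin{lemma}\label{pairing}
The pairing $\eta$ is perfect and graded symmetric, and $\Delta$ is its inverse.
\end{lemma}

\begin{proof}
Let $\phi\in\bH(I_\epsilon)$ and $c\in\bH((I\times I)^+)$. The intersection of $c$ with $r^{-1}\tau_*\phi\times[I]$ is supported where
\[
\re W(y)\geq-\re W(x)\geq\epsilon N(x).
\]
This set is proper over $y\in I^+$, so the intersection pushes forward to $\cH$. For $c=\Delta$, the result is $\phi$. For $c=\phi'\times\phi''$, it is $\eta(\phi,\phi')\phi''$. Hence $\Delta$ is inverse to $\eta$. Finally, $\Delta$ is an algebraic cycle invariant under exchange of the factors, so it is graded symmetric.
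\end{proof}

\subsection{Moduli space}

Let $B\to S$ be a family of $n$-pointed prestable curves over an algebraic stack of finite type. We allow $B$ to be unstable or disconnected.

Let $\fB\to S$ be the stack of pairs $(C,\rho)$. Here $C$ is a balanced twisted curve with marked gerbes $\Sigma_1,\dots,\Sigma_n$. The map $\rho:C\to B$ preserves the markings and, on coarse curves, contracts some trees of rational components and is otherwise an isomorphism. Put $\Sigma=\sum_i\Sigma_i$.

We recall the local structure of $\fB$ in the universal case, where $S$ is open in the stack $\fM$ of prestable curves \cite{Behrend,AGV}. A deformation of $C$ induces a unique deformation of $\rho$, so $\fB$ is \'etale over the smooth stack of twisted curves. The map $\fB\to\fM$ is flat of relative dimension zero. It pulls back the smoothing parameter of a node of $B$ to
\begin{equation}\label{chain}
\prod_j s_j^{r_j},
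\end{equation}
where the $s_j$ are the smoothing parameters of the nodes in the chain joining the two branches, and the $r_j$ are their orders. In particular, for every $S$, the map $\fB\to S$ is a flat local complete intersection morphism.

We treat two moduli problems at once, by setting
\[
\cK=\rho^*\omega_{B,\log}\ \text{ for Theorem \ref{main1}},\qquad
\cK=\omega_{C,\log}\ \text{ for Theorem \ref{main2}}.
\]
In the second case, we assume that $(X,W)$ is good. In both cases, there is a canonical map
\begin{equation}\label{toomega}
\cK\to\omega_{C,\log},
\end{equation}
given in the first case by pulling back logarithmic forms. It preserves the residues at the markings, and it is generically an isomorphism on each component that $\rho$ does not contract.

\begin{definition}
The stack $M=M_\beta(B/S)$ parameterizes points $(C,\rho)$ of $\fB$ together with a representable map $f:C\to\fX$ of class $\beta$ and an isomorphism $\zeta\circ f\cong\cK$. We require the group of automorphisms of these data over $B$ to be finite.
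\end{definition}

This is an open substack of a stack of sections over $\fB$. It is algebraic, locally of finite type, and Deligne--Mumford over $S$. When $B$ is stable, $\rho$ is the stabilization map. Thus, for $S=\M_{g,n}$, the second choice of $\cK$ gives the stack of stable R-maps.

\subsection{Evaluation maps}

The residue trivializes $\cK$ along $\Sigma_i$, so $f$ restricts to a map $\Sigma_i\to X$. Let $\cY$ be the stack of points of $\fB$ together with representable maps $\Sigma_i\to X$ for all $i$. We have morphisms
\[
M\xrightarrow{\ \ev\ }\cY\longrightarrow\fB\times I^n,
\]
the second of which is an \'etale gerbe over an open and closed substack. Let $w$ be the function on $\cY$ obtained by summing $W$ over the markings. Flat pullback from $S\times I^n$ gives a map
\[
\bH\big((I^n)^+\big)\to\bH(\cY^+/S),\qquad\alpha\mapsto\alpha_\cY.
\]

The deformations of $f$ that fix the curve and the restriction $f|_\Sigma$ are governed by
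\begin{equation}\label{pot}
R\Gamma\big(C,f^*T(-\Sigma)\big).
\end{equation}
This gives the usual perfect obstruction theory for $\ev$. We denote the relative intrinsic normal cone and the obstruction bundle stack by $\fC\subset\fE$ \cite{BF}.

\subsection{Cosection}

The function $W$ gives a section $W(f)$ of $\cK$ and a map $dW:f^*T\to\cK$. Using \eqref{toomega}, we obtain a cosection
\[
\sigma:H^1\big(C,f^*T(-\Sigma)\big)\xrightarrow{\ dW\ }H^1(C,\omega_C)\longrightarrow\C.
\]
We view $\sigma$ as a linear function on $\fE$. We fix the sign of the trace as follows: if $\alpha_a$ are local sections of $\omega_{C,\log}$ with regular differences, then the cocycle $\alpha_a-\alpha_b$ has trace equal to the sum of their residues at the markings.

\begin{lemma}\label{residue}
We have $w\circ\ev=0$. The linear function that $w$ therefore induces on $\fC$ is the restriction of $\sigma$.
\end{lemma}

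\begin{proof}
The image of $W(f)$ under \eqref{toomega} is a global logarithmic form, and the sum of its residues is $w\circ\ev$. This sum vanishes in any family by the residue theorem.

For the second assertion, work on charts. Embed $M$, with ideal $J$, in a scheme that is smooth over $\cY$. The curve and the maps $\Sigma_i\to X$ are defined over the thickening $V(J^2)$. Choose extensions $f_a$ of $f$ over $V(J^2)$, locally on the curve, that agree with the given maps on $\Sigma$. The differences $f_a-f_b$ represent the obstruction class
\[
o\in H^1\big(f^*T(-\Sigma)\big)\otimes J/J^2.
\]
By the construction of the embedding $\fC\subset\fE$, the function $\sigma|_\fC$ is defined by $\sigma(o)\in J/J^2$. Since
\[
dW(f_a-f_b)=W(f_a)-W(f_b),
\]
the element $\sigma(o)$ is the sum of the residues of the forms $W(f_a)$. This sum is $w$ modulo $J^2$.
\end{proof}

Let $D\subset M$ be the closed substack where $\sigma$ vanishes, with its reduced structure.

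\begin{proposition}\label{proper}
The map $D\to S$ is proper. Below any given value of $\cL\cdot\beta$, only finitely many classes $\beta$ have nonempty $D$.
\end{proposition}

\begin{proof}
By Serre duality, a point lies in $D$ exactly when the composite $f^*T\to\cK\to\omega_{C,\log}$ vanishes. We use the theorem of Abramovich--Vistoli \cite{AV}: twisted stable maps of fixed genus, number of markings, and degree to a family of proper Deligne--Mumford stacks with projective coarse space form a proper stack over the base. The assertions are local on $S$, so we may assume that $B$ is projective over a scheme $S$.

Suppose that $\cK=\rho^*\omega_{B,\log}$. Then a point of $M$ is a twisted stable map to the $X$-bundle $B\times_{B\C^*}\fX$ associated with $\omega_{B,\log}$. At a point of $D$, the components that are not contracted by $\rho$ map into the subbundle with fiber $\Crit(W)\subset X_c$. A contracted tree maps to a fiber $X$, and its image in $\Spec A$ is a point. That point is the vertex, because the tree meets a component that is not contracted. Hence the whole curve maps into the subbundle with fiber $X_c$. The coarse space of this subbundle is polarized by $\cL$ twisted by a sufficiently ample bundle on $B$. So the union of the $D$ with bounded $\cL\cdot\beta$ is closed in a proper stack of twisted stable maps.

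Now suppose that $\cK=\omega_{C,\log}$ and that $(X,W)$ is good. Let $K$ be the reduced critical locus. The points of $D$ are the maps to $[K/\C^*]$. By goodness, there is a relative coarse moduli map
\begin{equation}\label{coarse}
[K/\C^*]\to|K|\times B\C^*.
\end{equation}
Thus a point of $D$ induces a map $|C|\to|K|\times B$. Lifts along \eqref{coarse} form a discrete set up to isomorphism. On a component contracted in $|K|\times B$, any positive-dimensional group of automorphisms therefore lifts after a finite cover. It follows that the finiteness of automorphisms is equivalent to the stability of the coarse map.

On a connected component of $|K|\times B\C^*$, the bundle $\cL$ is an ample bundle tensored with a character. Since $\deg\omega_{C,\log}$ is fixed, a bound on $\cL\cdot\beta$ bounds the degree of the coarse map. So the coarse maps form a proper stack over $S$. Pull back \eqref{coarse} to their universal curve, using $\omega_{\log}$ for the second factor. The required lifts are the twisted stable maps to this pullback whose coarse map has degree one on every component and preserves the markings; stability forces such a coarse map to be an isomorphism. These lifts form a relatively proper stack, again by \cite{AV}.
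\end{proof}

Everything below is unchanged if $M$ is replaced by an open neighborhood of $D$. In particular, we may assume that $M$ is of finite type.

\section{Virtual Pullback with a Superpotential}\label{virtual}

\subsection{Construction}

In this subsection and the next, we retain only the following data:
\begin{itemize}
\item a stack $\cY$ over $S$ with a function $w$;
\item a Deligne--Mumford morphism $e:M\to\cY$ with $w\circ e=0$, and a perfect obstruction theory $\fC\subset\fE$ for it;
\item a linear function $\sigma$ on $\fE$ extending the function induced by $w$ on $\fC$.
\end{itemize}
As before, $D\subset M$ is the locus where $\sigma=0$.

Over $M\setminus D$, the set $\fE^+=\{\re\sigma\geq0\}$ is a bundle of half-spaces. Over $D$, it is all of $\fE$. By \eqref{halfline}, we have isomorphisms
\begin{equation}\label{reduction}
\bH(D/S)\xrightarrow{\ \sim\ }\bH(\fE|_D/S)\xrightarrow{\ \sim\ }\bH(\fE^+/S).
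\end{equation}

Let $t:\fD\to\A^1$ be the deformation to the normal cone of $e$ \cite{Kresch,Manolache}. It equals $\cY\times\C^*$ over $t\neq0$, and its central fiber is $\fC$. The function $w/t$ is regular on $\fD$ and restricts to $\sigma$ on $\fC$. Consider the closed subset
\[
P=\{t\in[0,\infty),\ \re(w/t)\geq0\}\subset\fD.
\]
Its fiber is $\cY^+$ for $t>0$ and $\fC^+$ for $t=0$.

\begin{lemma}\label{extend}
For any $F$ over $S\times[0,\infty)$, restriction is an isomorphism
\[
\bH\big(F/S\times[0,\infty)\big)\to\bH\big(F_{t>0}/S\times(0,\infty)\big).
\]
\end{lemma}

\begin{proof}
Let $j$ denote the inclusion of $\{t>0\}$. On $S\times[0,\infty)$, we have $\Q=Rj_*\Q$. Now apply the base change isomorphism $p^!Rj_*=Rj_*p^!$.
\end{proof}

Thus a class $\alpha\in\bH(\cY^+/S)$, regarded as constant in $t>0$, has a unique extension
\[
\widetilde\alpha\in\bH\big(P/S\times[0,\infty)\big).
\]

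\begin{definition}
The \emph{localized virtual pullback}
\[
e^!_\sigma:\bH(\cY^+/S)\to\bH(D/S)
\]
is obtained by taking the base change of $\widetilde\alpha$ to $t=0$, pushing it forward along $\fC^+\subset\fE^+$, and applying the inverse of \eqref{reduction}.
\end{definition}

It raises homological degree by twice the relative virtual dimension of $e$, and it commutes with the action of $H^*(\cY)$.

\begin{remark}\label{KL}
Suppose that $w=0$, that $\cY$ is smooth, and that $M$ is Deligne--Mumford. The fundamental class of $\cY$ specializes to $[\fC]$, which lies in $\{\sigma=0\}$. The inverse of \eqref{reduction} is computed by intersecting with a continuous section $\xi$ of the obstruction bundle that has $\re\sigma(\xi)<0$ away from $D$. This is the topological description of the localized Gysin map in \cite[Appendix]{KL}. So in this case $e^!_\sigma[\cY]$ is the homology class of the Kiem--Li virtual cycle.
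\end{remark}

\subsection{Functoriality}

\begin{proposition}\label{functorial}
The localized virtual pullback has the following properties.
\begin{enumerate}[(a)]
\item It commutes with base change along any $S'\to S$.
\item Let $u:\cY'\to\cY$ be a proper Deligne--Mumford morphism, and give $e':M\times_\cY\cY'\to\cY'$ the pulled-back data. Then $e^!_\sigma u_*=u_*e'^!_\sigma$.
\item Suppose that $e=u\circ e'$ with $u:\cY'\to\cY$ smooth, and that $e'$ has a perfect obstruction theory forming a compatible triangle with that of $e$ and the tangent complex of $u$. With the pulled-back function and cosection, $e^!_\sigma=e'^!_\sigma u^*$.
\item It commutes with products over $S$, where functions and cosections are added.
\item Let $S$ be a point. Suppose that $\alpha$ comes from a closed subset $F\subset\cY^+$, and that $D$ and $e^{-1}(F)$ are compact. Then $e^!_\sigma\alpha$ has the same degree as the ordinary virtual pullback $e^!\alpha\in\bH(e^{-1}(F))$.
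\end{enumerate}
\end{proposition}

\begin{proof}
In each of (a)--(d), we compare two classes over $[0,\infty)$ that visibly agree for $t>0$. By Lemma \ref{extend}, they are equal, and so they agree at $t=0$. We use primes for the objects associated with the second morphism.

For (a), the map $\fD'\to\fD\times_SS'$ is a closed immersion and an isomorphism for $t\neq0$. Compare the base change of $\widetilde\alpha$ with the pushforward of the extension formed over $S'$.

For (b), the map $\fD'\to\fD$ is proper. Compare the pushforward of $\widetilde\alpha$ with the extension of $u_*\alpha$.

For (c), the map $\fD'\to\fD$ is smooth. On central fibers, it is the restriction of the smooth surjection $\fE'\to\fE$, under which $\fC'$ is the preimage of $\fC$; see \cite[Section 3]{BF}. Compare the pullback of $\widetilde\alpha$ with the extension of $u^*\alpha$.

For (d), the deformation space of the product is closed in $\fD_1\times_{S\times\A^1}\fD_2$. In the subset of the latter where $t\geq0$ and $\re((w_1+w_2)/t)\geq0$, compare $\widetilde\alpha_1\times\widetilde\alpha_2$ with the extension of $\alpha_1\times\alpha_2$.

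Both maps in \eqref{reduction} commute with the four operations. This proves (a)--(d).

For (e), apply Lemma \ref{extend} to the part of $P$ lying over $F$. It shows that the specialization of $\alpha$ is a class $c\in\bH(\fE^+|_K)$, where $K=e^{-1}(F)\cup D$. By \eqref{halfline}, the class $c$ comes from $\fE|_D$, where it is the pullback of $e^!_\sigma\alpha$. The image of $c$ in $\bH(\fE|_K)$ is, by definition, the pullback of $e^!\alpha$. So the two classes agree in the homology of the compact set $K$.
\end{proof}

\subsection{The classes}

We return to the moduli spaces of Section \ref{setup}. By Lemma \ref{residue}, the construction applies to $\ev:M\to\cY$. By Proposition \ref{proper}, the map $p:D\to S$ is proper.

\begin{definition}\label{classes}
For $\alpha\in\bH((I^n)^+)$, set
\[
\Omega_B(\alpha):=\sum_\beta Q^\beta\,p_*\,\ev^!_\sigma(\alpha_\cY).
\]
The coefficients lie in $\bH(S/S)=H^*(S)$. For $\phi_1,\dots,\phi_n\in\cH$, we use the inclusion $(I^+)^n\subset(I^n)^+$ to define
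\[
\Omega_B(\phi_1,\dots,\phi_n):=\Omega_B(\phi_1\times\dots\times\phi_n).
\]
When $B$ is the universal curve over $\M_{g,n}$, the two choices of $\cK$ define $\Omega_{g,n}$ and $\Omega^R_{g,n}$, respectively.
\end{definition}

By Proposition \ref{functorial}(a), the class $\Omega_B$ commutes with every base change. We will use this in the following form:
\begin{equation}\label{homotopy}
\text{for a family $B$ over $S\times\A^1$, we have }\Omega_{B|_{t=0}}=\Omega_{B|_{t=1}}.
\end{equation}

\section{Gluing}\label{gluing}

\begin{proposition}\label{glue}
\begin{enumerate}[(i)]
\item If $B=B_1\sqcup B_2$, then $\Omega_B(\alpha_1\times\alpha_2)=\Omega_{B_1}(\alpha_1)\,\Omega_{B_2}(\alpha_2)$.
\item If $B$ is obtained from $\widetilde B$ by identifying its last two markings, then $\Omega_B(\alpha)=\Omega_{\widetilde B}(\alpha\times\Delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i), all of the data for $B$ are products over $S$ of the data for $B_1$ and $B_2$, so Proposition \ref{functorial}(d) applies.

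We prove (ii) in three steps. Tildes denote the objects associated with $\widetilde B$.

\emph{Choosing a node.} Let $\fB'$ parameterize points of $\fB$ together with a node of $C$ in the chain joining the two glued branches of $B$. Equivalently, $\fB'$ parameterizes points $\widetilde C\to\widetilde B$ of $\widetilde\fB$ together with a band-inverting isomorphism between the last two gerbes $\Sigma_+$ and $\Sigma_-$ \cite{AGV}. The map $\fB'\to\widetilde\fB$ is \'etale, and $u:\fB'\to\fB$ is finite. Let $r$ be the order of the chosen node. By \eqref{chain},
\[
[\fB]=u_*\big(r\,[\fB']\big)\quad\text{in }\bH(\fB/S).
\]
Indeed, this is an equality of cycles for the universal family $\widetilde B$, and the general case follows by base change.

Let $\cY'$ and $M'$ be the pullbacks of $\cY$ and $M$ to $\fB'$. By Proposition \ref{functorial}(b), we may compute $\Omega_B(\alpha)$ by applying the localized pullback for $M'\to\cY'$ to $r\,\alpha_{\cY'}$.

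\emph{Evaluating at the node.} Let $\cY''\to\cY'$ be the smooth morphism that adds the datum of a representable map $\Sigma_+\to X$. Trivializing $\cK$ at the node by the residue on the branch of $\Sigma_+$, we obtain a lift $M'\to\cY''$. If $\nu:\widetilde C\to C$ is the partial normalization, there is an exact sequence
\[
0\to\nu_*\big(\nu^*f^*T(-\Sigma-\Sigma_+-\Sigma_-)\big)\to f^*T(-\Sigma)\to f^*T|_{\Sigma_+}\to0.
\]
The cohomology of the first term governs $M'\to\cY''$, and that of the last term is the tangent complex of $\cY''\to\cY'$. So Proposition \ref{functorial}(c) applies. We may therefore use the localized pullback for $M'\to\cY''$, applied to the flat pullback of $\alpha\times r[I]$.

\emph{Normalizing.} A map from $C$ is a map from $\widetilde C$ together with an identification along $\Sigma_\pm$. The two bands are inverse to each other, and the two residue trivializations of $\cK$ differ by $-1$. Hence the two evaluations differ by $\tau$, and
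\[
\cY''=\widetilde\cY\times_{I\times I,\,\delta}I,\qquad M'=\widetilde M\times_{\widetilde\cY}\cY''.
\]
The obstruction theory of $M'\to\cY''$ is the pullback of \eqref{pot} for $\widetilde C$. The cosections agree because the trace maps commute with $\nu_*\omega_{\widetilde C}\subset\omega_C$. The functions agree because $W\circ\tau=-W$.

Now apply Proposition \ref{functorial}(b) to the finite map $\cY''\to\widetilde\cY$. By flat base change, it sends the pullback of $\alpha\times r[I]$ to the pullback of $\alpha\times\delta_*(r[I])=\alpha\times\Delta$. This proves (ii).
\end{proof}

\section{The Vacuum}\label{vacuum}

Forgetting a marking changes $\omega_{\log}$, so there is no evident forgetful map between our moduli spaces. We obtain the vacuum from unstable base curves instead. We write $H^*(B\C^*)=\Q[z]$.

\subsection{Two-pointed spheres}

\begin{lemma}\label{sphere}
Let $L$ be a line bundle on $S$, and let $B=\P(L\oplus\O)$, marked by its two canonical sections. Then $\Omega_B=\eta$.
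\end{lemma}

\begin{proof}
It suffices to treat the universal case $S=B\C^*$. Define an operator $\Pi$ on $\cH\otimes\Lambda[[z]]$ by
\[
\eta(\Pi\phi_1,\phi_2)=\Omega_B(\phi_1,\phi_2).
\]
Blow up $B\times\A^1$ along the second section over $t=0$. This degenerates $B$ to a chain of two copies of $B$. By \eqref{homotopy}, Proposition \ref{glue}, and Lemma \ref{pairing}, we have $\Pi^2=\Pi$.

Next we compute the leading term of $\Pi$. For the first choice of $\cK$, the bundle $\cK$ is trivial, so $f$ is a map to $X$. For the second, $\cK$ has total degree zero, so on $D$ the number $\cL\cdot\beta$ is the degree of the coarse map to $|\Crit(W)|$. In either case, $\cL\cdot\beta$ is a nonnegative integer on $D$. If it vanishes, then stability forces $|C|=B$ and $\beta=0$.

Set $z=0$, so that $S$ is a point, and take $\beta=0$. We may restrict to the open locus where $|C|=B$. There $C$ is a sphere with two orbifold points of the same order $r$, and $f$ factors through $B\mu_r$. Thus $M$ is the ordinary inertia stack $IX$, which has degree $1/r$ over $I$, and $\ev$ is the map
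\[
(\mathrm{id},\tau):IX\to IX\times IX.
\]
The nontrivial characters of $\mu_r$ contribute nothing to \eqref{pot}. The invariant part contributes $T_{IX}\otimes H^1(\P^1,\O(-2))$, which is the normal bundle of $\ev$. The ordinary virtual pullback is therefore the usual intersection product. Representing $\phi_1$ on $I_\epsilon$ and applying Proposition \ref{functorial}(e), we find that this term equals $\eta(\phi_1,\phi_2)$.

Hence $\Pi-1$ has positive order for the filtration by the sum of $\cL\cdot\beta$ and the power of $z$. So $\Pi$ is invertible, and an invertible idempotent is the identity.
\end{proof}

Assume that $2g-2+n>0$. Let $\fM'$ be the open stack of prestable $n$-pointed genus-$g$ curves that are either stable or have exactly one unstable component, a rational curve with two special points. Let $B'$ be its universal curve, and let $\mathrm{st}:\fM'\to\M_{g,n}$ be the stabilization map.

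\begin{lemma}\label{bridge}
We have $\Omega_{B'}=\mathrm{st}^*\Omega_{g,n}$.
\end{lemma}

\begin{proof}
Let $i:\fN\to\fM'$ be the smooth closed substack of unstable curves. The difference $c$ between the two sides vanishes on the complement of $\fN$. By the Gysin sequence, $c=i_*c'$ for some $c'$. On the other hand, Proposition \ref{glue} and Lemma \ref{sphere} show that $i^*c=0$. Thus $c'$ is annihilated by the Euler class of the normal bundle of $\fN$.

Each component of $\fN$ has a finite \'etale cover of the form $S\times B\C^*$, where $\C^*$ rotates the unstable component. The normal bundle is the sum of the smoothing lines of the one or two nodes on that component, and $\C^*$ acts on these with weights $\pm1$. The Euler class is therefore, up to sign, a monic polynomial in $z$. It is not a zero divisor, so $c'=0$.
\end{proof}

\subsection{One-pointed spheres}

Over $B\C^*$, consider the $\P^1$-bundle $B_1=\P(L\oplus\O)$, marked by only one of its canonical sections. Let $z$ be the first Chern class of the tangent line at that marking. We define the \emph{vacuum} $v(z)$ by
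\[
\eta\big(v(z),\phi\big)=\Omega_{B_1}(\phi).
\]

\begin{lemma}\label{tail}
Let $B$ have $n+1$ markings, and let $B^\circ$ be the same family with the last marking omitted. Then
\[
\Omega_{B^\circ}(\phi_1,\dots,\phi_n)=\Omega_B\big(\phi_1,\dots,\phi_n,v(\psi_{n+1})\big).
\]
\end{lemma}

\begin{proof}
Blow up $B^\circ\times\A^1$ along the omitted section over $t=0$. The central fiber is $B$ with a one-pointed $\P^1$-bundle attached at its last marking. The tangent line to this bundle at the node is dual to the tangent line to $B$, so its Chern class is $\psi_{n+1}$. Now apply \eqref{homotopy} and Proposition \ref{glue}.
\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

All of the preceding results hold for both choices of $\cK$.

The classes of Definition \ref{classes} are $S_n$-equivariant by construction, and they have coefficients in $\Lambda$ by Proposition \ref{proper}. Property (i) follows from base change, Proposition \ref{glue}, and Lemma \ref{pairing}.

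For (ii), let $B$ be the universal curve over $\M_{g,n+1}$. Then $B^\circ$ is classified by a map to $\fM'$ whose composite with $\mathrm{st}$ is $\pi$. The first identity follows from Lemmas \ref{tail} and \ref{bridge}. The second follows from Lemmas \ref{tail} and \ref{sphere}, applied to the three-pointed sphere.

For (iii), recall that $\fB\to S$ has relative dimension zero. By orbifold Riemann--Roch, the virtual dimension of $M$ over $S$ is
\[
\chi(C,f^*T)=(1-g)\dim X+c_1(T)\cdot\beta-\sum_i\mathrm{age}_i.
\]
Subtracting twice this number from the sum of the cohomological degrees of the insertions gives the formula.

It remains to identify the narrow classes in Theorem \ref{main2}. On a proper component of $I$, the function $W$ is constant and of weight one, hence zero. So $w=0$ when all sectors are narrow. By Proposition \ref{functorial}(c), we may replace $\cY$ by the stack of twisted curves. This replaces \eqref{pot} by the standard obstruction theory $R\Gamma(C,f^*T)$. Remark \ref{KL} now completes the proof. \qed

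\subsection{Proof of Corollary \ref{unit}}

Put $\mathbf{t}(z)=z(v(z)-v(0))$, which is divisible by $z^2$. The translated classes are
\[
\widehat\Omega_{g,n}=\sum_{m\geq0}\frac1{m!}\,p_{m*}\,\Omega_{g,n+m}\big(-,\mathbf{t}(\psi_{n+1}),\dots,\mathbf{t}(\psi_{n+m})\big),
\]
where $p_m$ forgets $m$ markings. The sum is finite for reasons of degree. It satisfies the gluing axiom by \cite[Section 2]{PPZ}, and $\widehat\Omega_{0,3}=\Omega_{0,3}$.

We check the unit axiom as in \cite{PPZ}. Pull $\widehat\Omega_{g,n}$ back along the map $\pi$ that forgets a new marking $\star$. If $D_j$ is the divisor where $j$ and $\star$ collide, then
\[
\pi^*\psi_j^k=\psi_j^k-D_j\,\pi^*\psi_j^{k-1},
\]
and the $D_j$ are disjoint. By Theorem \ref{main1}(ii), the terms without any $D_j$ insert $v(\psi_\star)$ at $\star$. The terms containing one $D_j$ insert $-\mathbf{t}(\psi_\star)/\psi_\star$. The total insertion is $v(0)$, so
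\[
\pi^*\widehat\Omega_{g,n}=\widehat\Omega_{g,n+1}(-,v(0)).\qed
\]

The existence of the unit has a consequence that does not mention curves.

\begin{corollary}
Suppose that $c_1(T)=\kappa\,c_1(\zeta)$ in $H^2(\fX,\Q)$ for some $\kappa\in\Q$; this is the Calabi--Yau condition. If $\cH\neq0$, then $\cH$ is nonzero in degree $2\kappa$.
\end{corollary}

\begin{proof}
Here $c_1(T)\cdot\beta=\kappa(2g-2+n)$ for every contributing $\beta$. By Theorem \ref{main1}(iii), three insertions with nonzero $\Omega_{0,3}$ have total degree $2\dim X+2\kappa$. Two insertions with nonzero pairing have total degree $2\dim X$. Since $\Omega_{0,3}(-,-,\one)=\eta\neq0$, the unit has a nonzero component of degree $2\kappa$.
\end{proof}

\section{Complete Intersections}\label{ci}

\subsection{Proof of Theorem \ref{main3}}

Let $I_Y$ and $I_Z$ be the rigidified inertia stacks of $Y$ and $Z$. The stack $I$ is a vector bundle over $I_Y$, whose fibers are the invariant parts of $E^\vee$. The function $W$ is linear on these fibers. Since $s$ takes values in the invariant part of $E$, the function vanishes identically on a fiber exactly over $I_Z$. Put $V=I|_{I_Z}$. By \eqref{halfline},
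\[
H^*_{CR}(Z)\cong\bH(V)\xrightarrow{\ \sim\ }\cH,\qquad\phi\mapsto\phi\cap[V].
\]

An R-map consists of a map $f:C\to Y$ and a field $p\in H^0(f^*E^\vee\otimes\omega_{C,\log})$. The locus $D$ is defined by $p=0$ and $f(C)\subset Z$, so it is the reduction of $\M_{g,n}(Z,\beta)$. We may restrict to the open neighborhood on which $f$ is stable.

Our insertions are supported on $V$. By Proposition \ref{functorial}(b), we may replace $M$ by the closed substack $M'$ on which $f(\Sigma)\subset Z$, and $\cY$ by the preimage $\cY'$ of $V^n$. The stack $\cY'$ is smooth, and $w$ vanishes on it. By Remark \ref{KL}, the class $\Omega^R_{g,n,\beta}(\phi_1,\dots,\phi_n)$ is the pushforward of
\[
\prod_i\ev_i^*(\phi_i)\cap[M']^{\vir}_\sigma,
\]
where the last class is the Kiem--Li cycle of $M'$. We compute this cycle by the method of Chang--Li \cite{CL}.

Deform $Y$ to the normal bundle $E|_Z$ of $Z$. The section $s/t$ extends over the deformation and vanishes transversally along $Z\times\A^1$. We obtain a family of stacks $M'_t$, with obstruction theories and cosections, whose degeneracy locus is $\M_{g,n}(Z,\beta)\times\A^1$. By Proposition \ref{functorial}(a), the localized class is independent of $t$. The stack $M'_0$ parameterizes
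\[
f\in\M_{g,n}(Z,\beta),\qquad x\in H^0\big(f^*E(-\Sigma)\big),\qquad p\in H^0\big(f^*E^\vee\otimes\omega_{C,\log}\big),
\]
and its superpotential is $\langle p,x\rangle$.

Let an auxiliary torus act with weight $1$ on $x$ and weight $-1$ on $p$. This action preserves the cosection. The fixed locus is $\M_{g,n}(Z,\beta)$, with its usual obstruction theory. By Serre duality, the moving part is
\[
F\oplus F^\vee[-1],\qquad F=R\Gamma\big(C,f^*E(-\Sigma)\big),
\]
which has a global two-term resolution. For an invariant cosection, the localization theorem of Chang--Kiem--Li \cite{CKL} expresses the localized cycle as the localized cycle of the fixed locus divided by the equivariant Euler class of the moving part. Here the cosection vanishes on the fixed locus, and the Euler class is
\[
e(F)/e(F^\vee)=(-1)^{\operatorname{rank}F}=(-1)^\chi.
\]
Therefore $[M']^{\vir}_\sigma=(-1)^\chi\,[\M_{g,n}(Z,\beta)]^{\vir}$, as required. \qed

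\subsection{The two phases}

Let $F_1,\dots,F_N$ be quasihomogeneous polynomials of degrees $d_1,\dots,d_N$ that cut out a smooth substack $Z\subset\P(w_1,\dots,w_m)$ transversally. The phases considered in \cite{CR} are
\[
X_+=\bigoplus_{j=1}^N\O_{\P(\vec w)}(-d_j)\qquad\text{and}\qquad X_-=\bigoplus_{i=1}^m\O_{\P(\vec d)}(-w_i),
\]
with $W=\sum_jp_jF_j(x)$ and with the R-symmetry scaling the $p_j$. Both are projective over the spectrum of the ring of invariants in $\C[x,p]$, which is graded by the degree in $p$ and has only constants in degree zero. By transversality, the critical locus is $Z$ in $X_+$ and is contained in $\P(\vec d)$ in $X_-$. So both phases are Landau--Ginzburg spaces, for arbitrary weights and degrees.

The positive phase is good, and Theorem \ref{main3} identifies $\Omega^R$ with the Gromov--Witten theory of $Z$ on all of $H^*_{CR}(Z)$. This does not require the divisibility $w_i\mid d_j$. The negative phase is good when the degrees are equal, and Theorem \ref{main2} then applies. For unequal degrees it is in general not good. Theorem \ref{main1} and Corollary \ref{unit} still give an all-genus CohFT with flat unit on its broad and narrow sectors together.

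\begin{thebibliography}{99}

\bibitem{AGV} D.~Abramovich, T.~Graber, and A.~Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem{AV} D.~Abramovich and A.~Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem{Behrend} K.~Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999).

\bibitem{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem{BMP} M.~Bertolini, I.~Melnikov, and M.~R.~Plesser, \emph{Hybrid conformal field theories}, J. High Energy Phys. (2014).

\bibitem{CKL} H.-L.~Chang, Y.-H.~Kiem, and J.~Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).

\bibitem{CL} H.-L.~Chang and J.~Li, \emph{Gromov--Witten invariants of stable maps with fields}, Int. Math. Res. Not. (2012).

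\bibitem{CLL} H.-L.~Chang, J.~Li, and W.-P.~Li, \emph{Witten's top Chern class via cosection localization}, Invent. Math. 200 (2015).

\bibitem{CJR} Q.~Chen, F.~Janda, and Y.~Ruan, \emph{The logarithmic gauged linear sigma model}, Invent. Math. 225 (2021).

\bibitem{CJW} Q.~Chen, F.~Janda, and R.~Webb, \emph{Virtual cycles of stable (quasi-)maps with fields}, Adv. Math. 385 (2021).

\bibitem{CFGKS} I.~Ciocan-Fontanine, D.~Favero, J.~Gu\'er\'e, B.~Kim, and M.~Shoemaker, \emph{Fundamental factorization of a GLSM, Part I: Construction}, Mem. Amer. Math. Soc. 289 (2023).

\bibitem{Clader} E.~Clader, \emph{Landau--Ginzburg/Calabi--Yau correspondence for the complete intersections $X_{3,3}$ and $X_{2,2,2,2}$}, Adv. Math. 307 (2017).

\bibitem{CR} E.~Clader and D.~Ross, \emph{Sigma models and phase transitions for complete intersections}, Int. Math. Res. Not. (2018).

\bibitem{FJR} H.~Fan, T.~Jarvis, and Y.~Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).

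\bibitem{FJRnew} H.~Fan, T.~Jarvis, and Y.~Ruan, \emph{A mathematical theory of the gauged linear sigma model}, Geom. Topol. 22 (2018).

\bibitem{FK} D.~Favero and B.~Kim, \emph{General GLSM invariants and their cohomological field theories}, preprint (2020).

\bibitem{GS} J.~Guffin and E.~Sharpe, \emph{A-twisted Landau--Ginzburg models}, J. Geom. Phys. 59 (2009).

\bibitem{GJR} S.~Guo, F.~Janda, and Y.~Ruan, \emph{All genus Landau--Ginzburg/Calabi--Yau correspondence for quintic 3-folds}, arXiv:2612.38690.

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem{Khan} A.~Khan, \emph{Virtual fundamental classes of derived stacks I}, preprint (2019).

\bibitem{KL} Y.-H.~Kiem and J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem{KL2} Y.-H.~Kiem and J.~Li, \emph{Quantum singularity theory via cosection localization}, J. Reine Angew. Math. 766 (2020).

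\bibitem{KO} B.~Kim and J.~Oh, \emph{Localized Chern characters for 2-periodic complexes}, Selecta Math. 28 (2022).

\bibitem{Kinjo} T.~Kinjo, \emph{Virtual classes via vanishing cycles}, preprint (2021).

\bibitem{Kresch} A.~Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).

\bibitem{Manolache} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem{PPZ} R.~Pandharipande, A.~Pixton, and D.~Zvonkine, \emph{Relations on $\M_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem{PV} A.~Polishchuk and A.~Vaintrob, \emph{Matrix factorizations and cohomological field theories}, J. Reine Angew. Math. 714 (2016).

\bibitem{Seidel} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem{Teleman} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

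\bibitem{Witten} E.~Witten, \emph{Phases of $N=2$ theories in two dimensions}, Nuclear Phys. B 403 (1993).

\end{thebibliography}

\end{document}
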